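# Non-interactive simulation of correlated distributions is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alice and Bob receive unlimited streams of $\rho$-correlated bits and cannot communicate. We prove that it is undecidable whether they can sample a given rational joint distribution to arbitrary accuracy. This holds for every rational $\rho\in(0,1)$, with an output alphabet depending only on $\rho$. The gap promise in the decidability theorems of Ghazi–Kamath–Sudan and De–Mossel–Neeman therefore cannot be removed in general. We also show that exact simulation from a fixed finite source is undecidable, and that the simulable region has no finite-letter characterization.

## 1. Introduction

Alice sees $X^n$ and Bob sees $Y^n$, where the pairs $(X_i,Y_i)$ are independent samples from a finite *source* $P$. A finite joint distribution $Q$ is *exactly simulable* from $P$ if it is the law of $(f(X^n),g(Y^n))$ for some $n,f,g$. It is *simulable* if it is a limit of such laws.

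The problem of determining which $Q$ are simulable goes back to Witsenhausen [1]. Maximal correlation and hypercontractivity give necessary conditions [1, 2]. The best general results concern the *gap* problem, in which $Q$ is promised to be either close to the simulable set or far from it.

- Ghazi, Kamath and Sudan [3] proved that the gap problem is decidable for binary outputs.
- De, Mossel and Neeman [4] proved this for all finite outputs, with an Ackermann-type bound on the number of samples.
- Ghazi, Kamath and Raghavendra [5] reduced the bound to an exponential. Wang [6] recently reduced it to a polynomial for each fixed source.
- For Gaussian sources, Heilman and Tarter [7] gave a bound independent of the accuracy.

These results do not decide whether a given $Q$ is simulable, which is described in [5] as a central question left open by Witsenhausen's work. Nor do they decide exact simulability, the question with which [4] begins. We show that both problems are undecidable.

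Let $P_\rho$ be the law of two uniform $\pm1$ bits with correlation $\rho$.

**Theorem 1.** *For every rational $\rho\in(0,1)$ there is a $k$ such that the following problem is $\Pi^0_1$-complete, and hence undecidable: given a rational distribution $Q$ on $[k]\times[k]$, is $Q$ simulable from $P_\rho$?*

**Theorem 2.** *There are a finite rational source $P^+$ and a $k$ such that exact simulability from $P^+$ of rational distributions on $[k]\times[k]$ is $\Sigma^0_1$-complete. In particular, no computable function of $Q$ bounds the number of samples needed.*

**Theorem 3.** *For $\rho$ and $k$ as in Theorem 1, the set of simulable distributions has an affine section that maps linearly onto a Cantor set in $\mathbb R$. Hence it is not definable in any o-minimal expansion of the real field.*

By Wilkie's theorem [8], Theorem 3 rules out every description of the region by a finite formula in the probabilities and entropies of finitely many auxiliary variables with bounded alphabets.

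**Outline.** We first find a finite distribution that forces the players to follow a particular infinite decision list (Section 3). From it we build tests that force them to share a labelling of an infinite two-dimensional grid (Section 4). Their outputs essentially reveal only the discounted frequencies of adjacent pairs of labels, which suffice to enforce the run of a Turing machine. The remaining obstacle is that $Q$ must specify these frequencies exactly, although they depend on the whole run. We cancel this dependence with decoy labels elsewhere in the grid (Section 5).

The plan is inspired by the undecidability theorems for graph densities [9] and quantum correlations [10]. The passage from approximate to exact structure in Lemma 5 is in the spirit of the bootstrapping arguments of [11]. Encoding computations by tiles is due to Hao Wang [12].

## 2. Preliminaries

Fix a rational $\rho\in(0,1)$ and put $\theta=(1+\rho)/2$. The source is $P_\rho$ unless stated otherwise. Implied constants, and the meaning of "large", depend only on $\rho$.

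**Limits.** We work with sequences of strategies and take all probabilities and expectations to be limits along a fixed nonprincipal ultrafilter. Two functions are *equal* if they differ with limiting probability $0$.

A *coordinate* is a sample with a sign, $\pm(X_i,Y_i)$. The index and sign may vary along the sequence. A *block* is a tuple of coordinates using distinct samples. We will meet infinite sequences of disjoint blocks, each finite initial part of which is defined for almost all members of the sequence of strategies.

Our functions read these blocks up to a stopping time with a geometric tail. Thus all infinite sums below are justified by truncation. For the same reason, any law produced by such functions from infinitely many samples is simulable.

**Two standard facts.** The first is hypercontractivity [13]. For an event $E$ of Alice and an event $E'$ of Bob,
$$\Pr[E\cap E']\le(\Pr[E]\Pr[E'])^{1/(1+\rho)}.\tag{1}$$

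The second is that for any $\pm1$-valued functions $F$ of Alice and $G$ of Bob, there is a coordinate $(X,Y)$ with
$$\Pr[F\ne X]+\Pr[G\ne Y]\le C\,(\rho+|\mathbb EF|-\mathbb E[FG]),\tag{2}$$
where $C=C(\rho)$. Indeed, by Fourier expansion the bracket is at least
$$\frac\rho2\sum_{|S|=1}(\hat F(S)-\hat G(S))^2+\frac{\rho-\rho^2}2\sum_{|S|\ne1}(\hat F(S)^2+\hat G(S)^2).$$
Now apply the Friedgut–Kalai–Naor theorem [14]: a Boolean function with Fourier weight at least $1-\delta$ on level one is $O(\delta)$-close to a signed variable.

**Tables.** If Alice has finite-valued functions $f_1,\dots,f_L$ and Bob has $g_1,\dots,g_L$, their *table* is the array of the laws of the pairs $(f_i,g_j)$. An array of distributions is *simulable* if it is a limit of tables. A table does not record the joint law of two functions of the same player.

**Lemma 4.** *There is an injective rational linear map $T\mapsto Q(T)$, from arrays of a given format to distributions, such that $T$ is simulable if and only if $Q(T)$ is.*

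*Proof.* Choose a surjection $\iota:\{\pm1\}^{n_0}\to[L]$ and set
$$Q(T)\big((x,a),(y,b)\big)=P_\rho^{\otimes n_0}(x,y)\,T_{\iota(x),\iota(y)}(a,b).$$
Given functions for $T$, each player uses $n_0$ fresh bits to select a function, and outputs these bits and its value.

Conversely, suppose $Q(T)$ is simulated. By (2), the outputs $x,y$ are the two sides of $n_0$ coordinates. These use distinct samples, since $x$ is uniform. Restrict each player's function to each value of this block. Every pair $(x,y)$ has positive probability, so the restrictions simulate $T$. ∎

## 3. Rulers

Write $*$ for an all-ones string. Given disjoint blocks $(X_0,Y_0),(X_1,Y_1),\dots$ of length $m$, Alice's *ruler* is the value of the first $X_j\ne *$. Bob's ruler is the value of the first $Y_j\ne *$. Each is uniform on $\Omega=\{\pm1\}^m\setminus\{*\}$. Let $\mathcal R$ be their joint law.

**Lemma 5.** *For large $m$, any functions $A$ of Alice and $B$ of Bob with joint law $\mathcal R$ are the rulers of some sequence of disjoint blocks.*

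*Proof.* Put $V(a,b)=\langle a,b\rangle+m^{-3}\langle a,b\rangle^2$, so that $|V|=O(m)$. For any $\Omega$-valued pair $(A,B)$ define
$$\Delta=\mathbb EV(A,B)-\mathbb E_{\mathcal R}V,\qquad \delta=\|\mathrm{law}(A)-\mathrm{unif}_\Omega\|_1+\|\mathrm{law}(B)-\mathrm{unif}_\Omega\|_1 .$$
Call the pair *admissible* if $\Delta\ge m^2\delta$. We prove the conclusion for all admissible pairs.

*Step 1: the pair is close to a block.* Admissibility gives $\delta=O(1/m)$. Apply (2) to each of the $m$ pairs of output bits, and let $e$ be the sum of the resulting error probabilities. Then
$$\mathbb E\langle A,B\rangle\le\rho m+m(\delta+2^{1-m})-e/C .$$
The expectation of $V$ on a single block is $\rho m+O(1/m)$, and $\mathbb E_{\mathcal R}V$ differs from it by $O(m2^{-m})$. So $m^2\delta\le m\delta+O(1/m)-e/C$, which gives $e=O(1/m)$.

Distinct bits of $A$ have correlation $O(1/m)$. Hence the $m$ coordinates use distinct samples and form a block $(X,Y)$. Since $|\mathbb E\langle A,B\rangle^2-\mathbb E\langle X,Y\rangle^2|\le m^2e$, we now get
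$$m^2\delta\le\Delta\le m\delta+O(m2^{-m})-e/C+e/m .$$
Therefore $e=O(m2^{-m})$.

*Step 2: removing the errors.* Let $A^\circ=X$ when $X\ne*$, and $A^\circ=A$ otherwise. Define $B^\circ$ likewise, and put
$$\varepsilon=\Pr[A\ne A^\circ]+\Pr[B\ne B^\circ]\le e.$$
With $\mathrm{dist}$ denoting Hamming distance, direct calculation gives
$$H_x(a):=\mathbb E[V(a,Y)\mid X=x]=\text{const}-\kappa(\mathrm{dist}(a,x)),\qquad \kappa(i)=2\rho i+4\rho^2m^{-3}i(m-i).$$
Put $\beta=4\rho^2m^{-3}$. The function $\kappa$ increases on $[0,2m]$, and $\kappa(i)+\kappa(j)-\kappa(i+j)=2\beta ij$. By the triangle inequality,
$$(H_x-H_*)(x)-(H_x-H_*)(a)\ge2\beta\qquad(x\ne*,\ a\ne x).\tag{3}$$

Let $\mathcal L(A,B)=\mathbb E[V(A,B)-H_*(A)-H_*(B)]$. Given Alice's entire input, $B^\circ=Y$ except with probability at most $\theta^m$. So (3) gives
$$\mathcal L(A,B^\circ)-\mathcal L(A^\circ,B^\circ)\le-(2\beta-O(m\theta^m))\Pr[A\ne A^\circ],$$
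and symmetrically for Bob. The mixed difference
$$\mathcal L(A,B)-\mathcal L(A,B^\circ)-\mathcal L(A^\circ,B)+\mathcal L(A^\circ,B^\circ)$$
is $O(m)\Pr[A\ne A^\circ,B\ne B^\circ]$, which is $O(m\varepsilon^{2/(1+\rho)})$ by (1). As $\varepsilon$ is exponentially small,
$$\mathcal L(A,B)\le\mathcal L(A^\circ,B^\circ)-\beta\varepsilon.\tag{4}$$

*Step 3: recursion.* Let $A',B'$ be the restrictions of $A,B$ to $X=*$ and $Y=*$ respectively. They are functions of the remaining samples, with parameters $\Delta',\delta'$. Put $\gamma=\Pr[X=Y=*]=(\theta/2)^m$. Splitting according to whether $X=*$ and whether $Y=*$ gives
$$\mathcal L(A^\circ,B^\circ)=\text{const}+\gamma\,\mathbb E[V(A',B')-V(A',*)-V(*,B')].$$
True rulers satisfy the same identity with $(A',B')\sim\mathcal R$. Writing $\mathcal L_{\mathcal R}$ for their value, we obtain
$$\mathcal L(A^\circ,B^\circ)-\mathcal L_{\mathcal R}\le\gamma(\Delta'+O(m)\delta').$$
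On the other hand, admissibility gives $\mathcal L(A,B)-\mathcal L_{\mathcal R}\ge\Delta-O(m)\delta\ge\Delta/2+\delta$. With (4),
$$\Delta/2+\delta+\beta\varepsilon\le\gamma(\Delta'+O(m)\delta').$$

We have $\mathrm{law}(A^\circ)-\mathrm{unif}_\Omega=2^{-m}(\mathrm{law}(A')-\mathrm{unif}_\Omega)$, and likewise for Bob. Thus $\delta+2\varepsilon\ge2^{-m}\delta'$, and so $\delta+\beta\varepsilon\ge\frac\beta42^{-m}\delta'+\frac\beta2\varepsilon$. Substituting and dividing by $\gamma$,
$$\Delta'\ge\frac{\Delta+\beta\varepsilon}{2\gamma}+\Big(\frac\beta4\theta^{-m}-O(m)\Big)\delta'\ \ge\ 2\Delta+\varepsilon+m^2\delta'.$$

So $(A',B')$ is admissible and $\Delta'\ge2\Delta\ge0$. Since $\Delta$ is bounded, iteration shows that every admissible pair has $\Delta=0$. In particular $\Delta'=0$, which forces $\varepsilon=0$. Thus $(X,Y)$ is the first block of a ruler. Repeat the argument with $(A',B')$. ∎

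One ruler certifies many other functions. Let $(E_a)$ be a finite family of disjoint subsets of $\{\pm1\}^m$, not all empty, such that membership in them ignores some fixed *spare* position. The associated *decision list* finds the first block lying in $\bigcup_aE_a$ and outputs the corresponding $a$.

**Lemma 6.** *Let $m$ be large. Let $B$ be Bob's ruler and $F_0$ a decision list of Alice on the same blocks. If a function $F$ of Alice has the same joint law with $B$ as $F_0$ does, then $F=F_0$.*

*The same holds if $F_0$ is the pair consisting of $X_0$ and a decision list on $X_1,X_2,\dots$. Both statements hold with the players exchanged.*

*Proof.* The noise operator is invertible. So there is a function $\varphi_a$ of the non-spare positions with $\mathbb E[\varphi_a(Y_j)\mid X_j]=1[X_j\in E_a]$. Let $\psi_a(y)=\varphi_a(y)\,1[y_{\rm spare}=-1]$. Since $\psi_a(*)=0$,
$$U_a:=\mathbb E[\psi_a(B)\mid\text{Alice's input}]=\sum_{j\ge0}\omega_j\,1[X_j\in E_a].$$
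Here $\omega_j$ is the conditional probability that $Y_0=\dots=Y_{j-1}=*$ and the spare bit of $Y_j$ is $-1$. It satisfies
$$\omega_j\ge(1-\theta)^{mj+1},\qquad \omega_{j+1}/\omega_j\le\theta^m/(1-\theta)\le1/3.$$
If $F_0$ stops at block $j$, then $U_{F_0}\ge U_a+\omega_j/2$ for every $a\ne F_0$. But $\mathbb EU_F=\mathbb E\psi_F(B)$ depends only on the law of $(F,B)$, so $\mathbb EU_F=\mathbb EU_{F_0}$. Hence $F=F_0$.

For the second statement, each bit of $X_0$ is a decision list that stops at once. So the first component of $F$ is $X_0$. The term $\omega_01[X_0\in E_a]$ is then a function of $a$ and Alice's output. Subtract it from $U_a$ and argue as before. ∎

## 4. A grid of hidden labels

### 4.1 The construction

Fix a large $r$, and put $s=2r$ and $m=8r$. Cut an infinite sequence of samples into *segments* $S_0,S_1,\dots$. Each segment consists of $r$ *horizontal* pairs and $r$ *vertical* pairs of samples. *Window* $n$ is the block $(S_n,S_{n+1})$.

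A player sees a pair as *even* if its two bits agree, and as *odd* otherwise. Its *sign* is its first bit. The two players' parities agree with probability $(1+\rho^2)/2$. Given both parities, each sign is uniform, and:

- if the parities agree, the signs have correlation $\sigma=2\rho/(1+\rho^2)\in(\rho,1)$;
- if the parities disagree, the signs are independent.

Put
$$c=\Big(\frac{1+\rho^2}4\Big)^s,\qquad d=\Big(\frac{1-\rho^2}4\Big)^s,\qquad c'=\Big(\frac{1+\rho^4}4\Big)^s .$$
The numbers $c$, $d/c$ and $c'/c$ are exponentially small in $s$.

For $\nu\in\{0,1\}$, a player scans the windows $\nu,\nu+2,\dots$. Let $u$ be the first whose $s$ horizontal pairs are not all even. If they are all odd, let the *pad* $p\in\{\pm1\}^s$ be their vector of signs. Otherwise let $p=0$. Define $v$ and $q$ in the same way from the vertical pairs. The player is *at* $(u,v)$ if both pads are nonzero.

The possible positions form the grid
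$$\mathbb G=\{(u,v)\in\mathbb Z_{\ge0}^2:u\equiv v \bmod 2\}.$$
The *parity* of a cell is $u\bmod2$. Two cells are *adjacent* if they differ by $(\pm1,\pm1)$. We also use the *row* $t=(u+v)/2$ and the *column* $x=(u-v)/2$. In these coordinates $\mathbb G$ is the cone $|x|\le t$ in $\mathbb Z^2$, with the usual adjacency.

Fix a finite set of *tiles*. A *configuration* $\eta$ assigns a tile to every cell. Put $h_\tau(a)=1$ if $\eta(a)=\tau$, and $h_\tau(a)=-1$ otherwise. Give each player the following functions, for $\nu\in\{0,1\}$ and each tile $\tau$:

- $R_\nu$, the ruler on the windows $\nu,\nu+2,\dots$;
- $D_1$, the value of the first of $S_1,S_3,\dots$ that is not $*$;
- $D_0$, the value of window $0$, together with that of the first of $S_2,S_4,\dots$ that is not $*$;
- $Z_\nu=(p,q)$, from the scan of parity $\nu$;
- $Z_{\nu,\tau}=(\{\pm p\},\{\pm q\},\,h_\tau(u,v)\,p\otimes q)$, from the same scan.

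The output alphabet of $Z_{\nu,\tau}$ consists of the triples $(\{\pm p\},\{\pm q\},\pm p\otimes q)$. Let $T(\eta)$ be the table of these functions. It is simulable.

Call $\eta$ *finite-state* if all these functions are computed by a finite automaton that reads the segments in order and halts almost surely. Then $T(\eta)$ is rational and computable from the automaton, because its entries are absorption probabilities of a finite rational Markov chain.

In particular, suppose that outside a finite set $\eta$ depends only on $t\bmod 4$, on $x$ truncated to a bounded interval, and on whether $x=t$. Then $\eta$ is finite-state.

### 4.2 Labels can be enforced

Let $w(a,b)$ be the probability that Alice is at $a$ and Bob is at $b$, each scanning with the parity of that cell. For $a=(\nu+2i,\nu+2j)$ we have
$$w_a:=w(a,a)=c^{i+j+2}.$$

**Lemma 7.** *Fix $\nu$. Let $p,q$ be Alice's pads and $p',q'$ Bob's. For any $\pm1$-valued functions $F$ of Alice and $G$ of Bob,*
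$$\mathbb E[FG\langle p,p'\rangle\langle q,q'\rangle]\le s^2\sigma^2\sum_aw_a,$$
*where the sum is over cells of parity $\nu$. Equality holds if and only if there are signs $h(a)$ such that $F=h(a)$ when Alice is at $a$, and $G=h(a)$ when Bob is at $a$.*

*Proof.* Let $M_{ab}(F,G)$ be the contribution of the event that Alice is at $a$ and Bob is at $b$. Let $h(a)$ be a most likely value of $F$ when Alice is at $a$, and put
$$\varepsilon_a=\Pr[F\ne h(a)\mid\text{Alice at }a]+\Pr[G\ne h(a)\mid\text{Bob at }a].$$

*Diagonal terms.* Condition on both players being at $a$. This fixes certain parities. What remains is a family of independent pairs of uniform bits with correlations $\sigma$ or $\rho$. Each player's input has the same law as when we condition only on that player being at $a$.

Let $\sigma_S$ be the product of the correlations over a set $S$ of these bits. Fourier expansion gives
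$$M_{aa}(F,G)=w_a\sum_S\lambda_S\hat F(S)\hat G(S),\qquad\lambda_S=\sum_{i,j}\sigma_{S\triangle\{i,j\}},$$
where $i$ ranges over the bits of $p$ and $j$ over the bits of $q$.

We have $\lambda_\emptyset=s^2\sigma^2$. For $S\neq\emptyset$, at most $s|S|$ of the pairs $\{i,j\}$ meet $S$, so
$$0\le\lambda_S\le s^2\sigma^3+s|S|\sigma^{|S|-2}\le s^2\sigma^3+O(s)\le\lambda_\emptyset-1.$$
Put $f=\hat F(\emptyset)$ and $g=\hat G(\emptyset)$. By Cauchy–Schwarz, the sum over $S$ is at most
$$\lambda_\emptyset fg+(\lambda_\emptyset-1)\sqrt{(1-f^2)(1-g^2)}\le\lambda_\emptyset-(1-fg).$$
Also $\varepsilon_a=\frac{1-|f|}2+\frac{1-h(a)g}2\le2(1-fg)$. Therefore
$$M_{aa}(F,G)\le w_a(s^2\sigma^2-\varepsilon_a/2).\tag{5}$$

*Off-diagonal terms.* Suppose $a$ has a smaller $u$-coordinate than $b$. In Alice's stopping window, her horizontal pairs are all odd and Bob's are all even. So $p$ is uniform and independent of $q$ and Bob's entire input. It follows that $M_{ab}(1,G)=0$ for every real-valued $G$. The same holds for the $v$-coordinate, and with the players exchanged.

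First let $b\ge a$ coordinatewise, with $b\neq a$. Then $M_{ab}(F,G)=M_{ab}(F-h(a),G)$. Given any input of Alice at $a$, the probability that Bob is at $a$ is a constant. The probability that he is at some $b\ge a$ other than $a$ is at most $(1+d/c)^2-1\le3d/c$ times that constant. Hence
$$\sum_{b\ge a,\ b\ne a}|M_{ab}(F,G)|\le6s^2(d/c)\,w_a\varepsilon_a.\tag{6}$$
The terms with $b\le a$ are bounded symmetrically.

Now let $a,b$ be incomparable. Then $M_{ab}(F,G)=M_{ab}(F-h(a),G-h(b))$. Consider the bilinear form
$$(\phi,\psi)\mapsto\mathbb E[1_{\text{Alice at }a}\,1_{\text{Bob at }b}\,\phi\psi],$$
with $L^2$ norms conditioned on the respective player's position. It is a tensor product over the horizontal and vertical parts of the windows and the remaining samples. The norms of its factors are as follows.

- If neither player's parities are prescribed, the norm is $1$.
- If both are prescribed, the norm is $c$ when they agree and $d$ when they are opposite.
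- If only one is prescribed, the norm is at most $\sqrt{c'}$.

For the last item, let $E$ be the event that Bob has his prescribed parities. Then
$$\|\mathbb E[1_E\psi\mid X]\|_2^2=\mathbb E[(1_E\psi)(Y)(1_E\psi)(\tilde Y)]\le c'\,\mathbb E[\psi^2\mid E],$$
where $Y,\tilde Y$ are $\rho^2$-correlated.

A direction in which the players stop after passing $i$ and $i'>i$ windows thus contributes at most
$$c^i\,d\,(c')^{(i'-i)/2}=c^{(i+i')/2+1}(d/c)(c'/c)^{(i'-i)/2}.$$
Taking $\phi=|F-h(a)|$ and $\psi=|G-h(b)|$ gives
$$|M_{ab}(F,G)|\le4s^2(d/c)^2(c'/c)^{\|a-b\|_1/4}\sqrt{w_a\varepsilon_a\,w_b\varepsilon_b}.\tag{7}$$

By (6), (7) and the AM–GM inequality, the off-diagonal terms total $O(s^2d/c)\sum_aw_a\varepsilon_a$. With (5), the expectation is at most
$$s^2\sigma^2\sum_aw_a-\tfrac14\sum_aw_a\varepsilon_a.$$
If every $\varepsilon_a$ is zero, the off-diagonal terms vanish and equality holds. ∎

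### 4.3 What the table reveals

For a parity $\nu$, an offset $o\in\{(0,0),(\pm1,\pm1)\}$ and tiles $\tau,\tau'$, define
$$N_{\nu,o,\tau,\tau'}(\eta)=\sum_a w(a,a+o)\,1[\eta(a)=\tau,\ \eta(a+o)=\tau'].$$
The sum is over cells $a$ of parity $\nu$ with $a+o\in\mathbb G$. All the weights are positive. Let $N(\eta)$ be the finite vector of these *statistics*.

Suppose $a,b$ are equal or adjacent, and neither has $u=0$ or $v=0$. Translating both by $(2,0)$ inserts two segments' worth of horizontal pairs that both players must see as even. This multiplies probabilities by $c$, and the same holds for $(0,2)$. For such cells, therefore,
$$w(a,b)=c^{\,t(a)}\times(\text{a rational depending only on }b-a\text{ and the parity of }a).\tag{8}$$

The *frame* is the set of cells with $\min(u,v)\le1$ or $|u-v|\le2$. Equivalently, $|x|\ge t-1$ or $|x|\le1$.

**Lemma 8.** *There are rational linear maps $\Pi$ and $\Psi$ such that:*

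1. *$N(\eta)=\Pi(T(\eta))$ for every $\eta$;*
2. *$T(\eta)-T(\zeta)=\Psi(N(\eta)-N(\zeta))$ whenever $\eta$ and $\zeta$ agree on the frame.*

*Proof.* (1) Put $n_\tau=(1+h_\tau)/2$. The matrix $n_\tau(u,v)\,p\otimes q$ is the average of a function of $Z_\nu$ and a function of $Z_{\nu,\tau}$. So the expected product of an entry of Alice's matrix for $\tau$ and an entry of Bob's for $\tau'$ is linear in the table.

Given all parities, signs of different pairs are independent and have mean zero. A pair of positions $(a,b)$ therefore contributes only if the two entries use the same horizontal pair and the same vertical pair. By choosing these pairs in the first or second segment of each window, we can make this happen exactly when $b=a+o$. The expectation is then
$$\sigma^2\sum_aw(a,a+o)\,n_\tau(a)\,n_{\tau'}(a+o).\tag{9}$$
This calculation is valid for arbitrary signs $h_\tau$.

(2) Fix one function for each player. Partition the probability space into pieces according to the indices at which the two functions stop.

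Exchanging the two samples in every horizontal pair of a window preserves the measure and each piece. Doing so in window $u$ negates $p$, which has the same effect on $Z_{\nu,\tau}$ as negating $h_\tau(u,v)$. The same is true of the vertical pairs in window $v$. So the output law on a piece can depend on $h_\tau(u,v)$ only if the other player's output reads both a horizontal pair of window $u$ and a vertical pair of window $v$.

On a piece, the output of $R_0$, $R_1$, $D_0$ or $D_1$ reads at most window $0$ and one other window. Against these functions, only labels on the frame matter.

If both functions are of type $Z$, labels matter only on pieces whose stopping cells $a,b$ are equal or adjacent. If both cells are in the frame, $\eta$ and $\zeta$ contribute equally to $T$ and to $N$. Otherwise the translation argument for (8) applies. It shows that the output law on the piece is $w(a,b)$ times a rational measure depending only on $b-a$, the parity of $a$, and the two tiles. Summing over pieces defines $\Psi$. ∎

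### 4.4 Rigidity

Let $\mathcal A$ be the affine hull of all the tables $T(\eta)$. It is a rational affine space, since $T$ is continuous in $\eta$ and finite-state configurations are dense.

**Proposition 9.** *The simulable arrays in $\mathcal A$ are exactly the tables $T(\eta)$.*

*Proof.* Take functions simulating an array in $\mathcal A$. They satisfy every affine equation common to all $T(\eta)$. In particular, every joint law that does not involve a label is the intended one.

By Lemma 5, the players' functions $R_0$ are rulers. Cutting their blocks in half defines segments $S_0,S_1,\dots$. Likewise $R_1$ defines segments $S_1',S_2',\dots$.

Apply Lemma 6 to Alice's $D_1$ against each of Bob's two rulers. It shows that $D_1$ is both the first non-$*$ value among $S_1,S_3,\dots$ and the first among $S'_1,S'_3,\dots$. So $S_1$ and $S_1'$ agree with probability greater than $1/2$. Different coordinates agree with probability at most $1/2$, so $S_1=S_1'$ as blocks. Conditioning on $S_1=*$ and repeating gives $S_n=S_n'$ for all odd $n$. The same argument with $D_0$, using the second statement of Lemma 6 against $R_0$, covers even $n\ge2$.

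Each of $p$, $q$, $\{\pm p\}$ and $\{\pm q\}$ is a decision list on the blocks of $R_\nu$. By Lemma 6, both players compute $Z_\nu$ and the first two components of $Z_{\nu,\tau}$ as intended. The third components are thus $F\,p\otimes q$ and $G\,p'\otimes q'$ for some $\pm1$-valued $F,G$.

Their expected inner product attains the bound of Lemma 7, because it does so in every $T(\eta)$. Hence $F$ and $G$ are given by a common sign function $h_\tau$ on the cells.

Finally, by (9) and $n_\tau^2=n_\tau$, the quantity
$$\sum_aw_a\Big(\sum_\tau n_\tau(a)-1\Big)^2$$
is an affine function of the table. It vanishes on $\mathcal A$. So each cell has exactly one $\tau$ with $h_\tau=1$, and the signs come from a configuration. ∎

## 5. Hiding a computation

We now use the coordinates $(t,x)$, with $t$ increasing upwards and $x$ to the right. The *boundary* is the line $x=t$. The *main zone* is $1\le x\le t$.

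### 5.1 Tiles and rules

Fix a universal Turing machine whose tape is infinite to the right. Given a description of a machine $M$, it accepts, rejects or runs forever as $M$ does on empty input. We arrange that it starts on the last input symbol and waits three steps before each move. On rejecting, it stays in a rejecting state. On accepting, it erases its tape and the head disappears.

Write this machine as a cellular automaton $\Phi:\Sigma^3\to\Sigma$ with blank symbol $0$. Put the initial tape $(z_x)$ for $M$ in positions $5,\dots,n$, and keep position $x$ frozen until time $x$. That is, let $\xi(t,0)=0$, let $\xi(t,x)=z_x$ for $x\ge t$, and let
$$\xi(t+1,x)=\Phi\big(\xi(t,x-1),\xi(t,x),\xi(t,x+1)\big)\qquad(1\le x\le t).$$
The computation begins at time $n$. For $t\ge n$, the support of $\xi(t,\cdot)$ lies in $[5,\,n+(t-n)/4]$.

The *real* tiles are the triples in $\Sigma^3$ containing no rejecting state. Write $\mathbf 0=(0,0,0)$. There are also a *wall* tile and two *arrows*, $\downarrow$ and $\leftarrow$. Every tile has a *barred* copy. This tile set does not depend on $M$.

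We impose four rules. Rules 2–4 ignore bars and apply only when the neighbour in question exists.

1. A barred tile has no right neighbour.
2. Above and below a wall are walls. To the right of a wall is $\mathbf 0$.
3. An arrow points at an arrow.
4. Horizontally adjacent real tiles overlap consistently in two symbols. A real tile directly above a real tile $\tau$ has middle symbol $\Phi(\tau)$.

The rules forbid certain pairs of tiles on adjacent cells. They therefore say exactly that certain entries of $N$ vanish.

The *run of $M$* puts walls on the column $x=0$ and the triple $(\xi(t,x-1),\xi(t,x),\xi(t,x+1))$ on each cell of the main zone, with bars on the boundary.

**Lemma 10.** *If some configuration obeys the rules and agrees with the run of $M$ on the boundary, then $M$ does not reject.*

*Proof.* The origin is a wall, so the whole column $x=0$ consists of walls. Following arrows from a cell in the main zone would lead to an arrow on this column or on the boundary, which is impossible. A wall in the main zone would extend down to the boundary, which is also impossible.

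So the main zone contains only real tiles. By Rules 2 and 4 and induction on $t$, they agree with the run. No tile contains a rejecting state. ∎

### 5.2 Decoys

**Lemma 11.** *There is an algorithm that, given $M$, either correctly reports that $M$ rejects, or outputs a rational vector $y$ and a finite-state configuration $\zeta$ with the following properties.*

1. *$\zeta$ agrees with the run on the boundary and has no other barred tiles.*
2. *If $M$ does not reject, some configuration $\eta$ obeys the rules, agrees with $\zeta$ on the frame, and has $N(\eta)=N(\zeta)+y$.*
3. *If $M$ accepts, this $\eta$ differs in only finitely many cells from a fixed finite-state configuration $\eta_\infty$ independent of $M$.*

*Proof.* **Slots.** A *pattern* is either a *single* unbarred real tile, or a horizontal or vertical *domino* of two such tiles obeying Rule 4. We exclude patterns consisting only of $\mathbf 0$'s. A pattern also specifies the parity of its lower-left cell, and the row of that cell is the row of an occurrence.

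Let $K$ be the denominator of $c$. For each pattern and each row $t\ge t_0$, reserve $K$ *slots* of the right shape and parity in the region $x<0$. Use a separate, well-spaced group of columns for each choice of pattern, slot number and $t\bmod4$. Only finitely many columns are needed. Choose them and $t_0$ so that the slots and their neighbours lie in $\mathbb G$ and outside the frame.

A slot is *off* if it is filled with $\mathbf 0$'s, and *on* if it contains its pattern. Fill the rest of the region $x<0$ with arrows, using $\leftarrow$ directly above a slot and $\downarrow$ elsewhere. This region obeys the rules whichever slots are on.

By (8), switching on a slot for a pattern $\pi$ in row $t$ adds $c^t\,\mathbf v_\pi$ to $N$, for a fixed rational vector $\mathbf v_\pi$.

**The statistics of the run.** Choose $t_1\ge\max(n+8,t_0)$ with $3\sum_{t>t_1}tc^t<c^{t_0}$. Compute the run through row $t_1+1$, and report rejection if it occurs.

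Let $\zeta$ be the run with all main-zone tiles above row $t_1$ replaced by $\mathbf 0$ (barred on the boundary), and with all slots off. Every nonzero tile of the run above row $t_1$ has $4\le x\le t-5$. So $\zeta$ satisfies property 1.

Suppose $M$ does not reject. Let $\zeta^+$ be the full run with all slots off. It obeys the rules and agrees with $\zeta$ on the frame. Let $\mu_\pi$ be the sum of $c^t$ over the occurrences of $\pi$ in the main zone above row $t_1$. We claim that
$$N(\zeta^+)-N(\zeta)=\sum_{\text{dominoes }\pi}\mu_\pi \mathbf v_\pi-3\sum_{\text{singles }\pi}\mu_\pi \mathbf v_\pi+y_0,\tag{10}$$
where $y_0$ is a rational vector computable from rows $t_1$ and $t_1+1$.

To see this, regard $N$ as a sum of cell terms and edge terms. For an occurrence of $\pi$ in row $t$, the vector $c^t\mathbf v_\pi$ consists of the changes, relative to $\mathbf 0$'s, in three kinds of terms:

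- the terms of its cells;
- the term of its internal edge, if it is a domino;
- the terms of fictitious edges joining its cells to arrows in all remaining directions.

The arrow in a given direction is always the same: $\leftarrow$ above, and $\downarrow$ otherwise. A nonzero tile above row $t_1+1$ belongs to four dominoes and one single. On the right of (10), its cell term is thus counted $4-3=1$ time, and each of its fictitious edges $3-3=0$ times. Each true edge above row $t_1$ is counted once. The discrepancy involves only rows $t_1$ and $t_1+1$, which proves (10).

**Cancellation.** Consider a series $\sum_{t\ge t_0}n_tc^t<c^{t_0}$ with nonnegative integer coefficients. It can be rewritten as $\sum_{t\ge t_0}b_tc^t$ with integers $0\le b_t<K$.

For a finite series, work from the highest index down, replacing $K$ copies of $c^{t+1}$ by $Kc$ copies of $c^t$. The result is again finite, and no carry reaches index $t_0$ because the sum is less than $c^{t_0}$. For an infinite series, take a limit point of the digit sequences of its partial sums.

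For a single $\pi$, expand $3\mu_\pi$ in this way and switch on $b_t$ of its slots in row $t$. For a domino $\pi$, expand $\mu_\pi$ and switch on $K-b_t$ of its slots in row $t$. Let $\eta$ be the configuration obtained from $\zeta^+$. By (10), every $\mu_\pi$ cancels, and
$$N(\eta)-N(\zeta)=y:=y_0+\frac{Kc^{t_0}}{1-c}\sum_{\text{dominoes }\pi}\mathbf v_\pi .$$
This vector is rational and can be computed without knowing the rest of the run.

If $M$ accepts, the run has finitely many nonzero real tiles, so all the expansions are finite. Outside a finite set, $\eta$ then has a zero main zone, all single slots off and all domino slots on. This describes $\eta_\infty$. ∎

## 6. Proofs of the theorems

Use the tile set of Section 5. The space $\mathcal A$, the maps $\Pi$ and $\Psi$, and the output alphabet size $k$ of $Q(T)$ now depend only on $\rho$.

**Proof of Theorem 1.** By [4, 5], there is a computable function $n_0(k,\delta)$ such that every simulable law is within $\delta$ of a law produced from $n_0(k,\delta)$ samples. Non-simulability is therefore recursively enumerable, and the problem lies in $\Pi^0_1$.

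For hardness, apply Lemma 11 to a machine $M$ and compute
$$T_M=T(\zeta)+\Psi(y).$$
Check the following conditions:

- $T_M$ is nonnegative and lies in $\mathcal A$;
- the entries of $\Pi(T_M)$ for pairs forbidden by the rules are zero;
- for each barred tile $\tau$, the entry $(0,(0,0),\tau,\tau)$ of $\Pi(T_M)$ equals that of $N(\zeta)$.

If they hold, put $Q_M=Q(T_M)$. If one fails, or if Lemma 11 reported rejection, let $Q_M$ be the law of a shared uniform bit. That law is not simulable, by (2).

If $M$ does not reject, Lemmas 8 and 11 give $T_M=T(\eta)$ for a configuration $\eta$ that obeys the rules and has the same boundary as $\zeta$. All checks pass, and $Q_M$ is simulable.

Conversely, suppose $Q_M$ is simulable. Then the checks passed. Lemma 4 and Proposition 9 give $T_M=T(\eta')$ for some configuration $\eta'$. Since $N(\eta')=\Pi(T_M)$, this configuration obeys the rules. By Rule 1 its barred tiles lie on the boundary, so the statistic of a barred tile $\tau$ is
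$$\sum_{t\ge0}c^{t+2}\,1[\eta'\text{ has }\tau\text{ on the boundary in row }t].\tag{11}$$
As $c<1/2$, this number determines the set of rows. Hence $\eta'$ agrees on the boundary with $\zeta$, and so with the run. By Lemma 10, $M$ does not reject.

Thus $Q_M$ is simulable if and only if $M$ does not reject, which is a $\Pi_1^0$-complete condition. ∎

**Proof of Theorem 2.** Take $\rho=1/2$ and an automaton for $\eta_\infty$, all of whose states are reachable. The *readout* of an infinite stream is the map sending each state to the output obtained by running the automaton on the stream from that state.

The readout is almost surely defined, takes finitely many values, and is itself computed by a finite automaton. So the joint law of Alice's and Bob's readouts is rational and simulable from $P_\rho$. Let a sample of $P^+$ consist of a sample of $P_\rho$ and an independent pair of readouts.

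Suppose $M$ accepts. Then $\eta$ and $\eta_\infty$ differ in finitely many cells. Whether a player stops at one of those cells, and at which one, is determined by a fixed finite number of initial segments. Every function in the table $T(\eta)$ is therefore determined by these segments and the readout of the remaining stream. With the selector bits of Lemma 4, this simulates $Q_M$ exactly from finitely many samples of $P^+$.

Suppose $M$ rejects. Then $Q_M$ is not simulable from $P_\rho$, and hence not from $P^+$.

The set of $M$ for which $Q_M$ is exactly simulable from $P^+$ is recursively enumerable. It contains every accepting machine and no rejecting machine. Those two sets are effectively inseparable, so any such set is creative, and hence $\Sigma_1^0$-complete by Myhill's theorem [15]. Exact simulability is itself recursively enumerable, so it is $\Sigma_1^0$-complete. A computable sample bound would allow it to be decided by exhaustive search. ∎

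**Proof of Theorem 3.** Consider the affine space of all $Q(T)$ such that $T\in\mathcal A$ and $\Pi(T)$ vanishes on the pairs forbidden by Rule 1. By Lemma 4 and Proposition 9, its simulable points correspond exactly to the configurations whose barred tiles all lie on the boundary.

For a fixed barred tile, the linear functional (11) maps these points onto
$$\Big\{\sum_{t\in S}c^{t+2}:S\subseteq\mathbb Z_{\ge0}\Big\},$$
which is a Cantor set. In an o-minimal structure, every definable subset of $\mathbb R$ is a finite union of points and intervals. ∎

**Open questions.** Our alphabet size $k$ is very large, and we do not know whether simulability is decidable for binary outputs. We also do not know whether Theorem 2 holds with $P_\rho$ itself in place of $P^+$.
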